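# Bayesian Estimation of a Spatial Deformation From a Single Realization of a Gaussian Field

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the nonstationary spatial model in which an isotropic Matérn field is observed through an unknown deformation of the plane. One realization is available, at $n$ scattered sites of a fixed square, with or without measurement error. The deformation was known to be consistently estimable on a regular grid, but the attainable rates were not known, nor was the behavior of a posterior distribution. Let $N=n$ for exact observations and $N=n^{1/(\nu+1)}$ for noisy ones, where $\nu$ is the smoothness of the field. We first obtain a posterior contraction theorem. It shows that a Gaussian series prior estimates a $\beta$-smooth Jacobian at the rate $N^{-\beta/(2\beta+2)}$, without knowledge of $\beta$ and without a logarithmic loss. We then construct an estimator that recovers the deformation itself at the nearly parametric rate $\sqrt{(\log N)/N}$. Finally, we show that both rates are minimax, so the logarithm is unavoidable. The contraction rate is derived in Rényi divergence, from likelihood ratio tests and moment bounds on pieces of the parameter space.

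**Keywords:** fixed-domain asymptotics; geometric rigidity; minimax rate; nonstationary covariance; posterior contraction rate; Rényi divergence; spatial deformation.

## 1. Introduction

Covariance estimation for a Gaussian field sampled densely in a bounded region has a large literature (Loh, 2015; Tang, Zhang and Banerjee, 2021; Li, Sun and Zhu, 2022; Korte-Stapff, Karvonen and Moulines, 2025; Simas and Wallin, 2026). These works treat homogeneous fields with finitely many unknown parameters. Much less is known when the dependence varies over space and is governed by an unknown function.

A standard model for such dependence, due to Sampson and Guttorp (1992), takes the field to be isotropic after an unknown change of coordinates. It arises in several settings.

1. *Environmental monitoring.* Terrain and wind make correlations decay at different speeds in different places and directions. Bayesian deformation models for such data were proposed by Damian, Sampson and Guttorp (2001) and Schmidt and O'Hagan (2003).
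2. *Deep Gaussian processes.* A two-layer model is a Gaussian field composed with a random warping of its input. Its hidden layer is a deformation with a prior (Damianou and Lawrence, 2013; Zammit-Mangion et al., 2022).
3. *Imaging.* The shape of a surface can be inferred from the distortion of a homogeneous texture in a single picture (Clerc and Mallat, 2003).

Often only one realization is observed. Perrin (1999) studied this situation on the line, and Guyon and Perrin (2000) studied certain planar deformations. Anderes and Stein (2008) gave a method for general planar deformations. The closest result to ours is that of Anderes and Chatterjee (2009). For a nondifferentiable field observed exactly on a regular grid, they constructed an estimator that converges uniformly on compact subsets, up to a rigid motion. To our knowledge, the optimal rate of convergence has remained open, and no consistency result is available for the posterior distribution of a planar deformation. Contraction theory for deep Gaussian processes (Finocchio and Schmidt-Hieber, 2023) concerns the composite regression function and does not address the hidden layer.

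In this paper, we determine the minimax rates for the deformation and for its Jacobian, and we show that a posterior attains the latter adaptively. The sites may be irregular, the field may have any smoothness, and the observations may be noisy. The covariance of the underlying isotropic field and the noise variance are taken as known. In this respect our setting is narrower than that of Anderes and Chatterjee (2009), who specify the covariance only through its local behavior.

The observations are strongly dependent, so tests for independent data do not apply. We use the device that Ning, Jeong and Ghosal (2020) introduced for regression with an unknown error covariance. The alternative is cut into pieces, and a Neyman–Pearson test is used against one point of each piece. A moment bound for likelihood ratios then extends that test to the whole piece. This gives contraction in Rényi divergence, which is afterwards converted to a distance between parameters. Their pieces are polynomially small, which costs a logarithmic factor. We use a moment of order slightly above one, on pieces as large as the rate itself. The main work is to compare divergences between the Gaussian laws with distances between deformations, in both directions.

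The model is

$$Y_i=Z(F(x_i))+\tau\varepsilon_i,\qquad i=1,\dots,n. \tag{1.1}$$

Here $x_1,\dots,x_n\in D=[0,1]^2$ are given, $\tau\ge0$ is fixed, and the $\varepsilon_i$ are independent standard normal variables, independent of $Z$. The field $Z$ is centered Gaussian on $\mathbb R^2$, with covariance

$$k(y)=\int e^{i\omega\cdot y}f(\omega)\,d\omega,\qquad f(\omega)=(1+|\omega|^2)^{-s},\qquad s=\nu+1,\quad \nu>0 .$$

A range parameter can be absorbed in $F$. Fix an integer $m\ge\max(3,\nu+1)$. Let $\mathcal F(B)$ be the set of maps $F:D\to\mathbb R^2$ such that

$$\|F\|_{C^m}\le B,\qquad \det DF>0,\qquad |F(x)-F(x')|\ge |x-x'|/B\quad\text{for all }x,x'\in D .$$

The parameter space is $\mathcal F=\mathcal F(B)$ for a fixed $B\ge4$. The effective sample size and the resolution are

$$N=\begin{cases}n,&\tau=0,\\ n^{1/(\nu+1)},&\tau>0,\end{cases}\qquad\qquad h=N^{-1/2}.$$

Rigid motions of $F$ do not change the law of the data. We therefore use the pseudometrics

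$$d_q(F,F')=\inf_{R\in SO(2),\,a\in\mathbb R^2}\|F-RF'-a\|_{H^q(D)},\qquad q=0,1 .$$

Thus $d_0$ measures the error in the map, and $d_1$ also measures the error in its Jacobian.

Our notation is as follows. We put $G_F=(DF)^TDF$, $K_F=[k(F(x_i)-F(x_j))]_{i,j}$ and $\Sigma_F=K_F+\tau^2I$. The density of $Y=(Y_1,\dots,Y_n)^T$ is $p_F$. The true map is $F_0$, with density $p_0$ and expectation $\mathbb E_0$. The Rényi divergence of order $1/2$ is $\rho(F,F')=-\log\int\sqrt{p_Fp_{F'}}$. The Frobenius norm is $\|\cdot\|_{HS}$, and $\langle\omega\rangle=(1+|\omega|^2)^{1/2}$. The space $H^{-q}$ is the dual of $H^q_0((0,1)^2)$, with $H^0=L^2$. The symbols $\lesssim$ and $\asymp$ hide constants that do not depend on $n$ or on the maps in the class under consideration. Between symmetric matrices they refer to the Loewner order. All statements are for sufficiently large $n$.

Section 2 specifies the priors and Section 3 states the results. Section 4 outlines a sampler. Section 5 contains the proofs, and Section 6 supplies two auxiliary lemmas.

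## 2. Prior specifications

### 2.1. General conditions

The conditions on a prior $\Pi$ on $\mathcal F$ involve only the $C^1$-norm. They make no reference to the covariance matrix.

**Assumption 1 (Prior).** There are numbers $\epsilon_n\to0$ with $N\epsilon_n^2\to\infty$, sets $\mathcal S_n\subset\mathcal F$ and a constant $C_1$ such that

- (a) $\Pi(\|F-F_0\|_{C^1}\le\epsilon_n)\ge e^{-N\epsilon_n^2}$;
- (b) $\Pi(\mathcal F\setminus\mathcal S_n)\le e^{-C_0N\epsilon_n^2}$;
- (c) $\mathcal S_n$ is covered by at most $e^{C_1N\epsilon_n^2}$ sets of $C^1$-diameter at most $\epsilon_n$.

The constant $C_0$ is fixed in the proof of Theorem 3.1. It depends only on the model and on the design constant in Assumption 2 below.

### 2.2. A Gaussian series prior

Take a compactly supported Daubechies wavelet basis of $L^2(\mathbb R^2)$ of class $C^m$. Normalize its elements $\psi_\lambda$ so that those at level $j$ have supremum norm of order one and $L^2$-norm $2^{-j}$. Level zero includes the scaling functions. Let $I_j$ index the elements at level $j$ whose support meets $D$, so that $|I_j|\asymp4^j$.

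Draw $J\ge1$ with probability proportional to $\exp(-4^J)$. Given $J$, put

$$F(x)=x+\sum_{j\le J}\sum_{\lambda\in I_j}\theta_\lambda\psi_\lambda(x),\qquad \theta_\lambda\overset{\rm ind}{\sim}\mathcal N(0,\sigma_j^2I_2),\qquad \sigma_j=2^{-j}\Big(\frac{2^J}{\sqrt N}\Big)^{j/J}. \tag{2.1}$$

The prior is the law of $F$ conditioned on $F\in\mathcal F$. The conditioning excludes maps that fold.

For $\beta>m-1$ and $L>0$, let $\mathcal F_\beta(L)$ consist of the maps in $\mathcal F(B/2)$ that can be written on $D$ as

$$F(x)=x+\sum_{j\ge0}\sum_{\lambda\in I_j}\theta_\lambda\psi_\lambda(x),\qquad |\theta_\lambda|\le L2^{-j(1+\beta)}\quad(\lambda\in I_j).$$

When the wavelet is smooth enough, this is the usual description of a Hölder–Zygmund ball of order $1+\beta$. The Jacobian then has smoothness $\beta$. The prior (2.1) depends on neither $\beta$ nor $L$.

## 3. Main results

### 3.1. Posterior contraction rate

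The sites must cover the square evenly at the scale $h$.

**Assumption 2 (Design).** For a constant $A$, every square of side $Ah$ in $D$ contains at least $nh^2$ sites, and every square of side $h$ contains at most $Anh^2$ sites. If $\tau=0$, then in addition $|x_i-x_j|\ge h/A$ for $i\ne j$.

When $\tau=0$, this is the usual quasi-uniformity. When $\tau>0$, it also holds with probability tending to one for independent sites drawn from a density bounded away from zero and infinity. Assumption 2 is in force from now on.

**Theorem 3.1 (Contraction).** *Let $F_0\in\mathcal F$, and let the prior satisfy Assumption 1. There is a constant $M$, depending only on $C_1,\nu,\tau,m,A,B$, such that*

$$\mathbb E_0\,\Pi\big(F:d_1(F,F_0)>M\epsilon_n\mid Y\big)\le4e^{-N\epsilon_n^2}.$$

**Corollary 3.2 (Adaptation).** *For the prior of Section 2.2, every $\beta>m-1$ and every $L>0$,*

$$\sup_{F_0\in\mathcal F_\beta(L)}\mathbb E_0\int d_1(F,F_0)^2\,d\Pi(F\mid Y)\lesssim N^{-\beta/(\beta+1)}.$$

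**Remark 1.** This is the rate of regression on a two-dimensional covariate with $N$ independent observations. Measurement error reduces $N$ from $n$ to $n^{1/(\nu+1)}$. The same reduction occurs in the estimation of the microergodic parameter of a stationary field (Tang, Zhang and Banerjee, 2021).

### 3.2. Recovery of the deformation

The map can be estimated much faster than its Jacobian. We show this with a minimum distance estimator.

Lemma 5.3 divides $D$ into cells $Q_z$ of side comparable to $h$, with centers $z$. For each cell it provides a vector $W_z\in\mathbb R^3$ of squared directional increments, whose mean is approximately a known function $\varphi_z(G_F(z))$. It also provides invertible linear maps $\Lambda_z(G,G')=\Lambda_z(G',G)$ such that

$$\varphi_z(G)-\varphi_z(G')=\Lambda_z(G,G')(G-G'). \tag{3.1}$$

For $F,F'\in\mathcal F$, define a matrix-valued step function and a criterion by

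$$T(F,F')=\sum_z\mathbb 1_{Q_z}\,\Lambda_z\big(G_F(z),G_{F'}(z)\big)^{-1}\big\{W_z-\varphi_z(G_F(z))\big\},$$

$$\Gamma(F)=\sup_{F'\in\mathcal F}\|T(F,F')\|_{H^{-1}}.$$

The criterion is continuous in the $C^1$-norm. Let $\hat F$ be the first element of a fixed countable dense subset of $\mathcal F$ for which $\Gamma(\hat F)\le\inf_{\mathcal F}\Gamma+h$. The supremum over a competitor $F'$ is in the spirit of the test-based estimators of Birgé (2006).

**Theorem 3.3 (Recovery).** *The estimator $\hat F$ satisfies*

$$\sup_{F_0\in\mathcal F}\mathbb E_0\,d_0(\hat F,F_0)^2\lesssim\frac{\log N}{N}.$$

**Remark 2.** For $v$ bounded in $C^m(D)$, interpolation gives $\|v\|_\infty\lesssim\|v\|_{L^2}^{m/(m+1)}$. Hence, after a rigid motion, $\hat F$ also converges uniformly on the whole square, at least at the rate $\{(\log N)/N\}^{m/(2m+2)}$.

### 3.3. Optimality

**Theorem 3.4 (Minimax rates).** *For every $\beta>m-1$ and $L>0$,*

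$$\inf_{\tilde F}\sup_{F_0\in\mathcal F_\beta(L)}\mathbb E_0\,d_1(\tilde F,F_0)^2\asymp N^{-\beta/(\beta+1)},$$

$$\inf_{\tilde F}\sup_{F_0\in\mathcal F_\beta(L)}\mathbb E_0\,d_0(\tilde F,F_0)^2\asymp\frac{\log N}{N},$$

*where the infima are over all estimators, possibly randomized.*

**Remark 3.** The second rate does not depend on $\beta$. In the plane, each dyadic scale contributes an error of order $1/N$ to the squared loss, and about $\log N$ scales contribute. We do not claim that the posterior of Section 2.2 attains this second rate.

## 4. Computational algorithms

The posterior for the prior (2.1) can be sampled by a Metropolis–Hastings chain on $J$ and the standardized coefficients $\theta_\lambda/\sigma_j$. The coefficients can be updated by the Crank–Nicolson proposal of Cotter et al. (2013), for which the acceptance ratio is the likelihood ratio. A move between $J$ and $J+1$ keeps the existing standardized coefficients and either drops the last level or draws it from the standard normal law. Its acceptance ratio also includes the prior odds of the two values of $J$. Proposals outside $\mathcal F$ are rejected. Each likelihood evaluation needs one Cholesky factorization of $\Sigma_F$. We make no claim about the mixing time.

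## 5. Proofs

The lemmas below also hold for $\mathcal F(2B)$, with different constants.

Let $\mathcal E$ denote extension from $D$ by higher-order reflection across its sides. It is bounded on $C^j$ for all $j\le m$, and it enlarges the area of a support by at most a constant factor. There is an open square $D'\supset D$ on which the maps $\mathcal EF$, $F\in\mathcal F$, are uniformly bi-Lipschitz. This follows from Taylor's formula for nearby pairs of points and from continuity for distant pairs. Their inverses have uniformly bounded derivatives up to order $m$. We write $F$ for $\mathcal EF$, and fix $\chi\in C_c^\infty(D')$ equal to one on $D$.

We shall use the representations

$$f(\omega)=\frac1{\Gamma(s)}\int_0^\infty t^{s-1}e^{-t(1+|\omega|^2)}dt,\qquad k(y)=\kappa\int_0^\infty t^{\nu-1}e^{-t}e^{-|y|^2/(4t)}dt, \tag{5.1}$$

where $\Gamma(s)$ is the gamma function and $\kappa=\pi/\Gamma(s)$.

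**Lemma 5.1.** *For $F,F'\in\mathcal F$, we have $K_F\asymp K_{F'}$, $\Sigma_F\asymp\Sigma_{F'}$ and $\Sigma_F\gtrsim nh^{2\nu+2}I$.*

*Proof.* By duality between $H^s(\mathbb R^2)$ and $H^{-s}(\mathbb R^2)$,

$$(c^TK_Fc)^{1/2}\asymp\sup\Big\{\sum_ic_i\,g(F(x_i)):\|g\|_{H^s(\mathbb R^2)}\le1\Big\}. \tag{5.2}$$

Consider the operators $g\mapsto\chi\,(g\circ F)$ and $g\mapsto(\chi g)\circ F^{-1}$, with the images extended by zero. They are uniformly bounded on $L^2$ and on $H^m$, and hence on $H^s$ by interpolation. Therefore $K_F\asymp K_{\rm id}$, which gives the first two claims.

If $\tau>0$, the last claim is immediate because $nh^{2\nu+2}=1$. If $\tau=0$, let $g$ be a sum of disjoint smooth bumps of radius $h/(3A)$ with $g(x_i)=c_i$. Interpolating between $L^2$ and $H^m$ gives $\|g\|_{H^s}\lesssim h^{-\nu}|c|$. Then (5.2) gives $K_{\rm id}\gtrsim h^{2\nu}I$, and $nh^2=1$. ∎

The next lemma bounds the Fisher information. It is a Hilbert–Schmidt estimate for the commutator of the covariance operator with a vector field.

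**Lemma 5.2.** *Let $F\in\mathcal F$, and let $u\in C^m(D;\mathbb R^2)$ vanish outside a square of side $\ell\in[h,1]$. The case $\ell=1$ imposes no restriction. Put $\dot\Sigma=\frac{d}{dt}\Sigma_{F+tu}|_{t=0}$. Then*

$$\|\Sigma_F^{-1/2}\dot\Sigma\,\Sigma_F^{-1/2}\|_{HS}^2\lesssim\ell^2\big(N\|u\|_{C^1}^2+\|u\|_{C^m}^2\big).$$

*Proof.* Put $y_i=F(x_i)$ and $v=(\chi\,\mathcal Eu)\circ F^{-1}$. Then

$$\dot\Sigma_{ij}=\nabla k(y_i-y_j)\cdot\{v(y_i)-v(y_j)\},$$

interpreted as zero when $y_i=y_j$. Also $\|v\|_{H^j}\lesssim\ell\|u\|_{C^j}$ for $j=1,m$. Write $k=k_1+k_2$, where $k_1$ and $k_2$ are the parts $t\le h^2$ and $t>h^2$ of the integral (5.1). Split $\dot\Sigma=\dot\Sigma^{(1)}+\dot\Sigma^{(2)}$ accordingly.

For the first part, $|y|\,|\nabla k_1(y)|\lesssim h^{2\nu}e^{-|y|^2/(8h^2)}$. Hence, for some $c>0$,

$$|\dot\Sigma^{(1)}_{ij}|\lesssim\|u\|_{C^1}h^{2\nu}e^{-c|x_i-x_j|^2/h^2}.$$

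This entry vanishes unless $x_i$ or $x_j$ lies in the support of $u$. By Assumption 2,

$$\|\dot\Sigma^{(1)}\|_{HS}^2\lesssim\|u\|_{C^1}^2h^{4\nu}(n\ell^2)(nh^2).$$

Dividing by $(nh^{2\nu+2})^2$, as Lemma 5.1 permits, bounds the contribution of this part by a multiple of $\ell^2N\|u\|_{C^1}^2$.

For the second part, let $f_2$ be the spectral density of $k_2$ and put $b(\omega)=\omega f_2(\omega)$. By (5.1),

$$|b(\omega)|\lesssim\langle\omega\rangle f(\omega),\qquad |Db(\omega)|\lesssim f(\omega)e^{-h^2|\omega|^2/2}. \tag{5.3}$$

Writing $v(y)=\int e^{i\zeta\cdot y}\hat v(\zeta)\,d\zeta$, we obtain

$$\dot\Sigma^{(2)}_{ij}=\iint e^{i\omega\cdot y_i-i\omega'\cdot y_j}\sqrt{f(\omega)f(\omega')}\;a(\omega,\omega')\,d\omega\,d\omega',$$

where

$$a(\omega,\omega')=\frac{i\,\hat v(\omega-\omega')\cdot\{b(\omega')-b(\omega)\}}{\sqrt{f(\omega)f(\omega')}}.$$

Define $S:L^2(\mathbb R^2)\to\mathbb C^n$ by $(Sg)_i=\int e^{i\omega\cdot y_i}\sqrt f\,g\,d\omega$. Then $SS^*=K_F\le\Sigma_F$, so $\Sigma_F^{-1/2}S$ is a contraction. Moreover $\dot\Sigma^{(2)}=S\mathcal AS^*$, where $\mathcal A$ is the integral operator with kernel $a$. The contribution of the second part is therefore at most

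$$\|a\|_{L^2}^2\le\int|\hat v(\zeta)|^2\,\mathcal I(\zeta)\,d\zeta,\qquad \mathcal I(\zeta)=\int\frac{|b(\omega+\zeta)-b(\omega)|^2}{f(\omega+\zeta)f(\omega)}\,d\omega .$$

On $\{|\omega|\ge2|\zeta|\}$, the mean value theorem and (5.3) bound the integrand by a multiple of $|\zeta|^2e^{-h^2|\omega|^2/4}$. This region contributes $O(N|\zeta|^2)$.

On $\{|\omega|<2|\zeta|\}$, the first bound in (5.3) shows that the integrand is at most a multiple of

$$\langle\zeta\rangle^{2s}\big(\langle\omega\rangle^{-2\nu}+\langle\omega+\zeta\rangle^{-2\nu}\big).$$

Its integral is $O(\langle\zeta\rangle^4)$ if $\nu<1$, $O(\langle\zeta\rangle^5)$ if $\nu=1$, and $O(\langle\zeta\rangle^{2s})$ if $\nu>1$. Each of these is $O(\langle\zeta\rangle^{2m})$. Thus $\|a\|_{L^2}^2\lesssim N\|v\|_{H^1}^2+\|v\|_{H^m}^2$. ∎

The opposite comparison uses local increments. Directional increments were used for this model by Anderes and Stein (2008) and Anderes and Chatterjee (2009). Higher-order increments at irregular sites were used for stationary fields by Loh (2015).

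Fix a compact convex set $\mathcal K$ of positive definite matrices. We choose it so that its interior contains the closure of $\{G_F(x):F\in\mathcal F,\ x\in D\}$.

**Lemma 5.3.** *There is a partition of $D$ into square cells $Q_z$, with centers $z$ and side $r\asymp h$, that has the following property. For each $z$ and each $e\in\{(1,0),(0,1),(1,1)\}$, there are a vector $c_{ze}\in\mathbb R^n$ and a smooth function $\varphi_{ze}$ on $\mathcal K$. Put*

$$U_{ze}=r^{-\nu}c_{ze}^TY,\qquad W_{ze}=U_{ze}^2-r^{-2\nu}\tau^2|c_{ze}|^2,$$

*and let $W_z$ and $\varphi_z$ collect the three directions. Then, uniformly in $z$ and $F\in\mathcal F$:*

- *(i) $\mathbb E_FW_z=\varphi_z(G_F(z))+O(r)$.*
- *(ii) The covariance matrix of $(U_{ze})_{z,e}$ has bounded spectral norm.*
- *(iii) For $G,G'\in\mathcal K$, the map $\Lambda_z(G,G')=\int_0^1D\varphi_z(G'+t(G-G'))\,dt$ is invertible. Its inverse, and the derivatives of its inverse of each fixed order, are bounded.*

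*Proof.* Let $r=1/\lfloor1/(L_0h)\rfloor$, where the constant $L_0$ will be chosen large. Consider the finite difference

$$\Delta=\sum_{i=0}^m(-1)^i\binom mi\delta_{w_i},\qquad w_i=z+\frac{i\,r}{4m}\,e .$$

Obtain $c=c_{ze}$ by replacing each $\delta_{w_i}$ with the vector given by Lemma 6.1 at $w_i$. For large $L_0$, the vector $c$ is supported on sites in the interior of $Q_z$. It annihilates polynomials of degree less than $m$. With constants independent of $L_0$, we have $\sum_j|c_j|\lesssim1$ and $|c|^2\lesssim1/(nh^2)$. In particular,

$$\Big|\sum_jc_jg(x_j)\Big|\lesssim r^m\sup_{Q_z}|D^mg| . \tag{5.4}$$

Put $\hat c(\omega)=\sum_jc_je^{i\omega\cdot(x_j-z)/r}$, and define

$$\varphi_{ze}(G)=\int|\hat c(G^{1/2}\omega)|^2|\omega|^{-2s}d\omega=(\det G)^{-1/2}\int|\hat c(\omega)|^2(\omega^TG^{-1}\omega)^{-s}d\omega .$$

*Proof of (iii).* We have

$$|\hat c(\omega)|\lesssim\min(1,|\omega|^m),\qquad \big|\hat c(\omega)-(1-e^{i\omega\cdot e/(4m)})^m\big|\lesssim|\omega|/L_0 .$$

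The function $\min(1,|\omega|^{2m})|\omega|^{-2s}$ is integrable. The second formula for $\varphi_{ze}$ therefore shows that its derivatives of each order are bounded on $\mathcal K$. It also shows that, as $L_0\to\infty$, $\varphi_{ze}$ converges in $C^1(\mathcal K)$, uniformly in $z$ and $n$, to

$$\int\big|1-e^{i\omega\cdot G^{1/2}e/(4m)}\big|^{2m}|\omega|^{-2s}d\omega=C_{m,\nu}\,(e^TGe)^\nu,\qquad C_{m,\nu}>0 .$$

The linear map $G\mapsto(e^TGe)_e$ is an isomorphism from the symmetric matrices onto $\mathbb R^3$. For the limit functions, $\Lambda_z$ is this isomorphism followed by a diagonal matrix with entries bounded away from zero. Fixing $L_0$ large enough gives (iii).

*Proof of (i).* Let $F_z(x)=F(z)+DF(z)(x-z)$, and put

$$V_t(F)=\sum_{i,j}c_ic_je^{-|F(x_i)-F(x_j)|^2/(4t)}=\frac t\pi\int\Big|\sum_jc_je^{i\omega\cdot F(x_j)}\Big|^2e^{-t|\omega|^2}d\omega .$$

By (5.1), and its analogue for $|\omega|^{-2s}$,

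$$c^TK_Fc=\kappa\int_0^\infty t^{\nu-1}e^{-t}V_t(F)\,dt,\qquad r^{2\nu}\varphi_{ze}(G_F(z))=\kappa\int_0^\infty t^{\nu-1}V_t(F_z)\,dt .$$

We show that these differ by $O(r^{2\nu+1})$.

By (5.4), $V_t(F_z)\lesssim\min\{1,(r^2/t)^m\}$. Since $1-e^{-t}\le t^{1/2}$ and $m>\nu+1/2$, inserting the factor $e^{-t}$ in the second integral changes it by $O(r^{2\nu+1})$.

For $x_i,x_j\in Q_z$, we have $|F(x_i)-F(x_j)|^2=(1+O(r))|F_z(x_i)-F_z(x_j)|^2$. Hence $|V_t(F)-V_t(F_z)|\lesssim r$, and the range $t\le r^2$ contributes $O(r^{2\nu+1})$.

For $t>r^2$, put $g=e^{i\omega\cdot F}$ and $g_z=e^{i\omega\cdot F_z}$. On $Q_z$ we have $|DF-DF(z)|\lesssim r$ and $|g-g_z|\lesssim|\omega|r^2$. The chain rule gives

$$|D^mg|+|D^mg_z|\lesssim\langle\omega\rangle^m,\qquad |D^m(g-g_z)|\lesssim\langle\omega\rangle^{m-1}(1+r|\omega|)^2 .$$

By (5.4),

$$|V_t(F)-V_t(F_z)|\lesssim r^{2m}\,t\int\langle\omega\rangle^{2m-1}(1+r|\omega|)^2e^{-t|\omega|^2}d\omega\lesssim r^{2m}(1+t^{1/2-m}).$$

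Integrating against $t^{\nu-1}e^{-t}$ over $t>r^2$ again gives $O(r^{2\nu+1})$.

*Proof of (ii).* It suffices to treat one direction $e$. The vectors $c_{ze}$ then have disjoint supports, and $r^{-2\nu}\tau^2|c_{ze}|^2\lesssim1$. So the noise contributes a bounded diagonal matrix.

For the field, we use the Bramble–Hilbert inequality (Dupont and Scott, 1980) together with Sobolev embedding. For $g\in H^s(Q_z)$, these give a polynomial $P$ of degree less than $\lceil s\rceil\le m$ such that

$$\|g-P\|_{L^\infty(Q_z)}\lesssim r^{s-1}|g|_{H^s(Q_z)}.$$

The squared seminorms are superadditive over disjoint cells. Hence

$$\sum_z\Big|\sum_j(c_{ze})_j\,g(x_j)\Big|^2\lesssim r^{2\nu}\|g\|_{H^s(\mathbb R^2)}^2 .$$

By (5.2) and the Cauchy–Schwarz inequality, (ii) holds for $F={\rm id}$. Lemma 5.1 extends it to every $F\in\mathcal F$. ∎

**Proof of Theorem 3.1.** We first establish contraction in Rényi divergence, and then pass to $d_1$.

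For $F,F'\in\mathcal F$, let $\gamma_1,\dots,\gamma_n$ be the eigenvalues of $\Sigma_{F'}^{-1}\Sigma_F$, and put

$$\delta^2(F,F')=\sum_i(\gamma_i-1)^2=\|\Sigma_{F'}^{-1/2}(\Sigma_F-\Sigma_{F'})\Sigma_{F'}^{-1/2}\|_{HS}^2 .$$

By Lemma 5.1, the $\gamma_i$ lie in a fixed interval $[1/C,C]$. Put $\eta=1/(2C)$. Simultaneous diagonalization gives

$$\rho(F,F')=\frac12\sum_i\log\frac{1+\gamma_i}{2\sqrt{\gamma_i}}\asymp\delta^2(F,F'), \tag{5.5}$$

$$\log\int p_F^{1+\eta}p_{F'}^{-\eta}=-\frac12\sum_i\{\eta\log\gamma_i+\log(1+\eta-\eta\gamma_i)\}\lesssim\delta^2(F,F').$$

The last inequality holds because each summand vanishes to second order at $\gamma_i=1$.

**Part I.** Write $t_n=N\epsilon_n^2$. If $\|F-F'\|_{C^1}\le\epsilon_n$, the segment joining $F$ and $F'$ lies in $\mathcal F(2B)$. Integrate Lemma 5.2 along it, with $u=F-F'$, and use Lemma 5.1 to compare the covariance matrices. This gives $\delta^2(F,F')\lesssim t_n+1$. Hence, for a constant $C_2$,

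$$\int p_F^{1+\eta}p_{F'}^{-\eta}\le e^{C_2t_n}\qquad\text{whenever }\|F-F'\|_{C^1}\le\epsilon_n. \tag{5.6}$$

We first bound the denominator of the posterior. Let $\Pi_0$ be the prior conditioned on the ball in Assumption 1(a), and put $C_3=(C_2+1)/\eta$. By Markov's inequality, Jensen's inequality and (5.6),

$$\mathbb P_0\Big(\int\frac{p_F}{p_0}\,d\Pi_0<e^{-C_3t_n}\Big)\le e^{-\eta C_3t_n}\int\mathbb E_0\Big(\frac{p_0}{p_F}\Big)^\eta d\Pi_0\le e^{-t_n}.$$

Outside this event, $\int(p_F/p_0)\,d\Pi\ge e^{-(C_3+1)t_n}$. We take $C_0=C_3+2$.

Next we construct the test. Let $\mathcal B_n=\{F\in\mathcal S_n:\rho(F,F_0)>M't_n\}$. Intersect the sets in Assumption 1(c) with $\mathcal B_n$, and choose a point $F_i$ in each nonempty piece. The Neyman–Pearson test $\phi_i=\mathbb 1\{p_{F_i}\ge p_0\}$ satisfies

$$\max\{\mathbb E_0\phi_i,\ \mathbb E_{F_i}(1-\phi_i)\}\le\int\sqrt{p_0p_{F_i}}\le e^{-M't_n}.$$

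For $F$ in the same piece, Hölder's inequality and (5.6) give

$$\mathbb E_F(1-\phi_i)\le\{\mathbb E_{F_i}(1-\phi_i)\}^{\frac\eta{1+\eta}}\big\{\mathbb E_{F_i}(p_F/p_{F_i})^{1+\eta}\big\}^{\frac1{1+\eta}}\le\exp\Big\{\frac{C_2-\eta M'}{1+\eta}\,t_n\Big\}.$$

Let $\phi=\max_i\phi_i$. For sufficiently large $M'$,

$$\mathbb E_0\phi\le e^{(C_1-M')t_n}\le e^{-t_n},\qquad \sup_{F\in\mathcal B_n}\mathbb E_F(1-\phi)\le e^{-C_0t_n}.$$

By Fubini's theorem and Assumption 1(b),

$$\mathbb E_0\Pi\big(\rho(F,F_0)>M't_n\mid Y\big)\le2e^{-t_n}+e^{(C_3+1)t_n}\cdot2e^{-C_0t_n}=4e^{-t_n}. \tag{5.7}$$

**Part II.** Let $\mathbf C$ be the matrix with columns $r^{-\nu}c_{ze}$. By Lemma 5.3(ii), $\Sigma_{F_0}^{1/2}\mathbf C$ has bounded spectral norm. Therefore

$$\sum_z|\mathbb E_FW_z-\mathbb E_0W_z|^2\le\|\mathbf C^T(\Sigma_F-\Sigma_{F_0})\mathbf C\|_{HS}^2\lesssim\delta^2(F,F_0).$$

There are $r^{-2}\asymp N$ cells, so the squared errors in Lemma 5.3(i) sum to $O(1)$. By (3.1), Lemma 5.3(iii) and (5.5),

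$$\sum_z|G_F(z)-G_{F_0}(z)|^2\lesssim\rho(F,F_0)+1 .$$

The functions $G_F$ are uniformly Lipschitz, so the same bound holds for $N\|G_F-G_{F_0}\|_{L^2}^2$. Lemma 6.2 now gives

$$N\,d_1(F,F_0)^2\lesssim\rho(F,F_0)+1 .$$

Together with (5.7), this proves the theorem. ∎

**Proof of Corollary 3.2.** We verify Assumption 1, with constants that are uniform over $\mathcal F_\beta(L)$. Let $J_0$ be the largest integer with $4^{J_0(1+\beta)}\le N$. Put $\epsilon_n=C'2^{-J_0\beta}$ for a large constant $C'$, so that $N\epsilon_n^2\asymp C'^24^{J_0}$. Let $\tilde\Pi$ be the law (2.1) before conditioning.

If $J=J_0$, then $\sigma_j\asymp2^{-j(1+\beta)}$ for $j\le J_0$. Let $\theta^0_\lambda$ be coefficients of $F_0$ as in the definition of $\mathcal F_\beta(L)$. Consider the event that $J=J_0$ and

$$|\theta_\lambda-\theta^0_\lambda|\le2^{-J_0(1+\beta)}\quad\text{at all levels }j\le J_0 .$$

Since $|\theta^0_\lambda|\lesssim\sigma_j$, its $\tilde\Pi$-probability is at least

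$$\exp\Big\{-4^{J_0}-C\sum_{j\le J_0}4^j(J_0-j+1)\Big\}\ge\exp(-C_44^{J_0}).$$

On this event, $\|F-F_0\|_{C^i}\lesssim2^{-J_0(1+\beta-i)}$ for $1\le i\le m$. Since $F_0\in\mathcal F(B/2)$ and $1+\beta>m$, it follows that $F\in\mathcal F$. Condition (a) therefore holds for large $C'$. Also $\tilde\Pi(\mathcal F)\ge\exp(-C_44^{J_0})$.

Let $\mathcal S_n$ consist of the maps (2.1) in $\mathcal F$ with

$$J\le J_1=J_0+C_5,\qquad \sum_{j\le J}\sum_{\lambda\in I_j}|\theta_\lambda|^2/\sigma_j^2\le C_64^{J_0}.$$

Choose $C_5$ large, and then $C_6$ large. The tail of $J$ and the chi-square tail bound then give (b), even after division by $\tilde\Pi(\mathcal F)$.

For fixed $j$, the scale $\sigma_j$ increases with $J$. So $\sigma_j\lesssim2^{-j(1+\beta)}$ whenever $j\le J\le J_1$. On $\mathcal S_n$, the coefficients at level $j$ thus lie in a Euclidean ball of radius $O(2^{J_0-j(1+\beta)})$ and dimension of order $4^j$.

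A ball of radius $R$ in $\mathbb R^p$ is covered by $\{C+CR/(w\sqrt p)\}^p$ cubes of side $w$, by comparison of volumes. Take $w$ to be a small multiple of $2^{-J_0(1+\beta)}$. Products of these cubes have $C^1$-diameter at most $\epsilon_n$, and the logarithm of their number is at most a multiple of

$$\sum_{j\le J_1}4^j(J_1-j+1)\lesssim4^{J_0}.$$

This proves (c). Since $d_1$ is bounded on $\mathcal F$, Theorem 3.1 bounds the risk by a multiple of $\epsilon_n^2+e^{-N\epsilon_n^2}\lesssim N^{-\beta/(\beta+1)}$. ∎

**Proof of Theorem 3.3.** By (3.1) and the symmetry of $\Lambda_z$,

$$T(F_0,\hat F)-T(\hat F,F_0)=\sum_z\mathbb 1_{Q_z}\{G_{\hat F}(z)-G_{F_0}(z)\}.$$

The right side differs from $G_{\hat F}-G_{F_0}$ by $O(h)$ uniformly. Lemma 6.2 and the definition of $\hat F$ give

$$d_0(\hat F,F_0)\lesssim\|G_{\hat F}-G_{F_0}\|_{H^{-1}}\lesssim\Gamma(F_0)+h .$$

It remains to show that $\mathbb E_0\Gamma(F_0)^2\lesssim(\log N)/N$.

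Put $\xi_z=W_z-\mathbb E_0W_z$. By Lemma 5.3(i), replacing $W_z-\varphi_z(G_{F_0}(z))$ by $\xi_z$ changes $\Gamma(F_0)$ by $O(h)$. The covariance matrix of $(\xi_z)_z$ is twice the entrywise square of that of $(U_{ze})_{z,e}$. By Lemma 5.3(ii) and Schur's inequality for entrywise products, it has bounded spectral norm.

To handle the supremum over $F'$, we separate the dependence on $z$ from the dependence on $G_{F'}(z)$. Identify symmetric matrices with $\mathbb R^3$. Take a fixed smooth cutoff, supported in the interior of $\mathcal K$ and equal to one at every $G_{F'}(x)$. Multiply $\Lambda_z(G_{F_0}(z),\cdot)^{-1}$ by this cutoff, and expand the product in a Fourier series on a large cube. By Lemma 5.3(iii), there are a constant $b_0$ and deterministic linear maps $a_{zl}$ such that, at every $G=G_{F'}(x)$,

$$\Lambda_z(G_{F_0}(z),G)^{-1}=\sum_{l\in\mathbb Z^3}a_{zl}\,e^{ib_0l\cdot G},\qquad \|a_{zl}\|\lesssim\langle l\rangle^{-6}.$$

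Put $X_l=\sum_z\mathbb 1_{Q_z}a_{zl}\xi_z$. The function $x\mapsto e^{ib_0l\cdot G_{F'}(x)}$ has $C^1$-norm $O(\langle l\rangle)$, uniformly in $F'$. It is therefore a multiplier on $H^{-1}$ of norm $O(\langle l\rangle)$. On $Q_z$, it differs from its value at $z$ by $O(h\langle l\rangle)$. Consequently,

$$\Gamma(F_0)\lesssim h+\sum_l\langle l\rangle\big(\|X_l\|_{H^{-1}}+h\|X_l\|_{L^2}\big). \tag{5.8}$$

Splitting the Fourier integral at $|\omega|=1/r$ gives $\|\mathbb 1_{Q_z}\|_{H^{-1}}^2\lesssim r^4\log(1/r)$. Since the covariance matrix of $(\xi_z)_z$ has bounded norm,

$$\mathbb E_0\|X_l\|_{H^{-1}}^2\lesssim\langle l\rangle^{-12}\sum_z\|\mathbb 1_{Q_z}\|_{H^{-1}}^2\lesssim\langle l\rangle^{-12}\frac{\log N}N,\qquad \mathbb E_0\|X_l\|_{L^2}^2\lesssim\langle l\rangle^{-12}.$$

Minkowski's inequality applied to (5.8) completes the proof, because $\sum_{l\in\mathbb Z^3}\langle l\rangle^{-5}<\infty$. ∎

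**Proof of Theorem 3.4.** The upper bounds are attained by a draw from the posterior (Corollary 3.2) and by $\hat F$ (Theorem 3.3).

For the lower bounds, let $J_0$ be as in the proof of Corollary 3.2. Let $I_j'$ index the wavelets at level $j\ge1$ that are supported in the interior of $D$. For a fixed $j_0$, we have $|I_j'|\asymp4^j$ whenever $j\ge j_0$. Consider the family

$$F_\theta(x)=x+\sum_{j=j_0}^{J_0}\sum_{\lambda\in I_j'}\theta_\lambda\psi_\lambda(x)\binom10,\qquad |\theta_\lambda|\le\kappa_02^{-j(1+\beta)},$$

with real coefficients. For a small constant $\kappa_0$, it lies in $\mathcal F_\beta(L)$.

We first remove the rigid motions. These wavelets are orthogonal to affine functions. So the $L^2$-projection of $F_\theta-RF_{\theta'}-a$ on the affine maps is $x\mapsto(I-R)x-a$. It follows that

$$\|I-R\|+|a|\lesssim\|F_\theta-RF_{\theta'}-a\|_{L^2}.$$

The triangle inequality and the wavelet characterization of Sobolev norms then give

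$$d_q(F_\theta,F_{\theta'})^2\gtrsim\|F_\theta-F_{\theta'}\|_{H^q}^2\asymp\sum_j4^{j(q-1)}\sum_{\lambda\in I_j'}(\theta_\lambda-\theta_\lambda')^2 . \tag{5.9}$$

Replacing an estimator by a $d_q$-nearest member of the family at most doubles its loss. We may therefore assume that $\tilde F=F_{\tilde\theta}$.

Give the $\theta_\lambda$ independent squared-cosine priors on their intervals. At level $j$, this prior has Fisher information $O(4^{j(1+\beta)})=O(N)$. By Lemma 5.2 with $\ell\asymp2^{-j}$, the Fisher information of the data for $\theta_\lambda$ is at most a multiple of

$$4^{-j}(N4^j+4^{jm})\lesssim N .$$

The van Trees inequality (Gill and Levit, 1995) states that the Bayes mean squared error of a real parameter is at least the reciprocal of the sum of the prior information and the average Fisher information. Applied conditionally on the other coordinates, it gives $\mathbb E(\tilde\theta_\lambda-\theta_\lambda)^2\gtrsim1/N$ for every $\lambda$. By (5.9), the Bayes risk for $d_q^2$ is at least a multiple of

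$$\frac1N\sum_{j=j_0}^{J_0}4^{jq}.$$

This has order $(\log N)/N$ for $q=0$, and order $N^{-\beta/(\beta+1)}$ for $q=1$. ∎

## 6. Supplement: auxiliary results

The first lemma is a form of local polynomial reproduction (compare Wendland, 2005, Chapter 3), with averaging added to control the noise.

**Lemma 6.1.** *There is a constant $C$ with the following property. For every $w\in D$ at distance more than $Ch$ from the boundary, there is a vector $c\in\mathbb R^n$, supported on sites within distance $Ch$ of $w$, such that*

$$\sum_j|c_j|\le C,\qquad |c|^2\le\frac C{nh^2},\qquad \sum_jc_jP(x_j)=P(w)$$

*for all polynomials $P$ of degree less than $m$.*

*Proof.* Fix points $b_1,\dots,b_p$ in the unit disc that are unisolvent for these polynomials. For a large constant $A'$, let $\mu_i$ be the uniform probability vector on the sites in the square of side $Ah$ centered at $w+A'hb_i$. Assumption 2 gives $|\mu_i|^2\le1/(nh^2)$.

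In the coordinates $(x-w)/(A'h)$, the vector $\mu_i$ is supported within distance $A/A'$ of $b_i$. Hence, for large $A'$, the matrix of moments of the $\mu_i$ is close to the invertible Vandermonde matrix of the $b_i$. Solving the moment equations gives $c=\sum_ia_i\mu_i$ with bounded coefficients $a_i$. ∎

The next lemma recovers a map from the metric that it induces. Its first inequality is a case of the rigidity theorem of Friesecke, James and Müller (2002). The second is a nonlinear counterpart of the $L^2$ Korn inequality of Amrouche et al. (2006). We prove both by the classical negative-norm argument for Korn's inequality.

**Lemma 6.2.** *For $F,F_0\in\mathcal F$,*

$$d_1(F,F_0)\lesssim\|G_F-G_{F_0}\|_{L^2},\qquad d_0(F,F_0)\lesssim\|G_F-G_{F_0}\|_{H^{-1}}.$$

*Proof.* Let $q\in\{0,1\}$, and let $\Omega=(0,1)^2$. We use Bogovskiĭ's theorem (Galdi, 2011, Section III.3): every $g\in C_c^\infty(\Omega)$ with integral zero is the divergence of a vector field $w\in C_c^\infty(\Omega)$ with $\|w\|_{H^{q+1}}\lesssim\|g\|_{H^q}$.

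Fix $g_0\in C_c^\infty(\Omega)$ with integral one. For $\alpha\in C^1(D)$, put $\bar\alpha=\int\alpha g_0$. Apply the theorem to $g-g_0\int g$, for an arbitrary test function $g$, and integrate by parts. This yields

$$\|\alpha-\bar\alpha\|_{H^{-q}}\lesssim\|\nabla\alpha\|_{H^{-q-1}}. \tag{6.1}$$

We also use that multiplication by a $C^j$ function is bounded on $H^{-j}$.

Write the polar decomposition $DF(DF_0)^{-1}=R(\alpha)U$. Here $U$ is positive definite and $R(\alpha)$ is the rotation by an angle $\alpha$. Since $D$ is simply connected and $m\ge3$, both $\alpha$ and $U$ can be taken uniformly bounded in $C^2$. From

$$U^2-I=(DF_0)^{-T}(G_F-G_{F_0})(DF_0)^{-1}$$

we obtain

$$DF=R(\alpha)DF_0+E,\qquad E=R(\alpha)(U+I)^{-1}(DF_0)^{-T}(G_F-G_{F_0}).$$

Hence $\|E\|_{H^{-q}}\lesssim\|G_F-G_{F_0}\|_{H^{-q}}$.

Let $E_1,E_2$ be the columns of $E$. The equality of the mixed partial derivatives of $F$, and of those of $F_0$, gives

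$$R(\alpha+\pi/2)\,DF_0\binom{\partial_2\alpha}{-\partial_1\alpha}=\partial_1E_2-\partial_2E_1 .$$

The matrix on the left has an inverse that is bounded in $C^2$. Therefore $\|\nabla\alpha\|_{H^{-q-1}}\lesssim\|E\|_{H^{-q}}$, and (6.1) gives $\|\alpha-\bar\alpha\|_{H^{-q}}\lesssim\|E\|_{H^{-q}}$.

Finally,

$$R(\alpha)-R(\bar\alpha)=(\alpha-\bar\alpha)\int_0^1R'\big(\bar\alpha+t(\alpha-\bar\alpha)\big)\,dt,$$

and the integral is bounded in $C^1$. It follows that

$$\|DF-R(\bar\alpha)DF_0\|_{H^{-q}}\lesssim\|G_F-G_{F_0}\|_{H^{-q}}.$$

For $q=0$, Poincaré's inequality gives the first claim. For $q=1$, apply the $L^2$ case of (6.1) to the components of $F-R(\bar\alpha)F_0$ to obtain the second. ∎
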